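\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\PO}{\mathbb P\Omega\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\Dh}{D_{\mathrm{hor}}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Cohomological dimension of strata]{On the cohomological dimension of the strata of holomorphic abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the coherent cohomological dimension of the non-hyperelliptic components of the projective strata of holomorphic abelian differentials grows linearly with the genus, uniformly in the signature. For the minimal strata it is asymptotic to $\alpha g$, where $\alpha$ is a positive constant. The main step is a superadditivity property, obtained by attaching holomorphic differentials to the poles of a differential of the second kind. The positivity of $\alpha$ comes from two test curves in the moduli space of multi-scale differentials.
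\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An \emph{abelian differential} of genus $g$ is a pair $(X,\omega)$ made of a smooth complex projective curve of genus $g$ and a non-zero holomorphic one-form on it. The orders of the zeroes of $\omega$ form a partition $\mu=(m_1,\dots,m_n)$ of $2g-2$. The pairs with a given $\mu$, taken up to scaling of $\omega$, are the points of the \emph{projective stratum} $\PO_g(\mu)$, which has dimension $2g-2+n$. Allowing negative entries in $\mu$ gives the meromorphic strata. We write $P_g=\PO_g(2g-2)$ for the \emph{minimal stratum}.

The \emph{cohomological dimension} $\cd(U)$ of a variety $U$ is the largest integer $i$ such that $H^i(U,\mathcal F)\neq0$ for some coherent algebraic sheaf $\mathcal F$. It vanishes exactly when $U$ is affine. It bounds from above the dimension of the complete subvarieties of $U$, and from below the length of its affine stratifications.

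The meromorphic strata are affine, and so are the hyperelliptic components and the non-varying strata of low genus \cite{Chen}. Much less is known about the other holomorphic strata. Their unprojectivized versions contain no complete curve \cite{Gen}, and the same holds for the projective strata of genus at most $5$ \cite{Mul}. Mondello \cite{Mon} bounded by $g$ the Dolbeault cohomological dimension, which is the analytic counterpart of $\cd$. The study of the cohomological dimension of the holomorphic strata is proposed in \cite[Problem 6.2]{CY}, where even the question of their affineness is listed as open.

\smallskip
Our main result gives the order of growth of this invariant.

\begin{theorem}\label{thm:main}
There is a real number $\alpha>0$ with the following properties.
\begin{itemize}
\item The quotient $\cd(P_g)/g$ tends to $\alpha$ when $g$ tends to infinity.
\item For every $\varepsilon>0$ and every $g$ large enough in terms of $\varepsilon$, each non-hyperelliptic component $Q$ of each holomorphic stratum $\PO_g(\mu)$ satisfies
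\[\cd(Q)\geq(\alpha-\varepsilon)\,g\,.\]
\end{itemize}
\end{theorem}

Since $\cd(Q)\le\dim Q\le 4g-4$, the linear order cannot be improved. The theorem rests on the following inequality, which compares strata of different genera.

\begin{theorem}\label{thm:add}
Let $g_1,\dots,g_r\geq2$ and $g\geq g_1+\dots+g_r+2$. Each non-hyperelliptic component $Q$ of each holomorphic stratum of genus $g$ satisfies
\[\cd(Q)\geq \cd(P_{g_1})+\dots+\cd(P_{g_r})\,.\]
\end{theorem}

To prove it, we fix a \emph{differential of the second kind}, meaning a meromorphic differential without residues, and we plumb a varying element of $P_{g_i}$ into its $i$-th pole. This construction is local and analytic. We show in Section~\ref{sec:psi} that the cotangent line at the zero is semiample on the compactification of $P_{g_i}$. This lets us turn the plumbing into an affine morphism of schemes in Section~\ref{sec:glue}.

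\smallskip
Theorem~\ref{thm:add} is useful only if some term on its right hand side is positive. Such a term is provided by Section~\ref{sec:test}.

\begin{prop}\label{prop:base}
For $g$ large enough, $\cd(P_g)\geq1$.
\end{prop}

Here we use test curves to prevent regular functions from having poles along the horizontal boundary. The computation involves the loci of curves of genus $h$ with a differential of type $(2h;-2)$, whose class was obtained for $h=3$ by Castorena and Gendron \cite{CG}.

\smallskip
A consequence for affine covers and stratifications is given in Corollary~\ref{cor:cover}. We do not determine the value of $\alpha$. Our results concern algebraic sheaves, and they do not decide whether a stratum contains a complete curve, which is the other question of \cite[Problem 6.2]{CY}.

\section{Background}

This section gathers the known results used in the proofs. We work over $\mathbb C$ and divisor classes have rational coefficients. The singularities of the differentials are labelled, so that a stratum with $n$ singularities is a closed substack of $\M_{g,n}$.

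\subsection{Cohomological dimension}\label{sec:cd}

A stratum has the same cohomological dimension as its coarse space. This dimension is preserved by finite surjective morphisms \cite[Proposition 1.1]{Har}, so the labelling is harmless. Quasi-coherent sheaves have no cohomology in degree greater than $\cd$. Hence $\cd(U')\leq\cd(U)$ if there is an affine morphism $U'\to U$.

If $U$ is quasi-affine, then every coherent sheaf is a quotient of a free one. In this case $\cd(U)$ is the largest $i$ such that $H^i(U,\OO)\neq0$.

\subsection{The multi-scale differentials}\label{sec:msd}

Let $B=\PO_g(\mu)$ be a holomorphic or meromorphic stratum. The moduli space $\overline B$ of projectivized multi-scale differentials is a smooth proper Deligne--Mumford stack, in which the complement of $B$ is a normal crossing divisor \cite{BCGGM}. Its coarse space is projective \cite{CCM}.

A point of $\overline B$ consists of a stable pointed curve whose components are arranged in levels, a differential on each level, and a class of prong-matchings. At a \emph{horizontal} node the differential has two simple poles. At a \emph{vertical} node it has order $k-1\geq0$ on the upper branch and $-k-1$ on the lower one. We need only one case of the global residue condition: the residue at a separating vertical node is zero if the upper side lies above the lower branch and has no marked pole.

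We denote by $\Dh$ the divisor of points with a horizontal node. The rest of the boundary is the \emph{vertical boundary} $V$. It is the union of divisors $D_\Gamma$ indexed by the graphs with two levels and no horizontal edge. The branches of $V$ at a point correspond to the passages between consecutive levels. Let $\ell_\Gamma$ be the least common multiple of the numbers $k$ attached to the edges of $\Gamma$, and let $t_\Gamma$ be a local equation of $D_\Gamma$. The ratio between the sizes of the differential just below and just above the passage is comparable to $|t_\Gamma|^{\ell_\Gamma}$. If $\Gamma$ has one edge, then $t_\Gamma$ is the smoothing parameter of the node at the points with two levels.

Let $\eta$ be the class of the tautological line bundle, and let $\mathcal X_\Gamma^\perp$ be the lower part of the universal curve over $D_\Gamma$. The divisor of the universal differential gives
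\[c_1(\omega_{\log})=\eta+\sum_i(m_i+1)Z_i+\sum_\Gamma\ell_\Gamma\mathcal X^\perp_\Gamma\,,\]
where the $Z_i$ are the marked sections. We restrict this relation to $Z_i$, or we multiply it by $c_1(\omega_{\log})$ and push forward. This yields the standard formulas (see \cite{CMZ,CCM})
\begin{equation}\label{eq:rel}
(m_i+1)\psi_i=\eta+\sum_{\Gamma\,:\,i\text{ below}}\ell_\Gamma D_\Gamma\,,\qquad
\kappa_1=\chi\,\eta+\sum_\Gamma\chi_\Gamma^\perp\,\ell_\Gamma D_\Gamma\,.
\end{equation}
Here $\chi=2g-2+n$, and $\chi^\perp_\Gamma<\chi$ is the degree of $\omega_{\log}$ on the lower level. The class $\kappa_1$ is ample on $\Mb_{g,n}$ and the classes $\psi_i$ are nef.

Suppose now that $\mu$ has a single zero $z$, of order $m$, and that its other entries are poles. By stability, a component with no node going down must contain $z$. So the lowest level is irreducible, and the part below any passage is connected and contains $z$. Writing $\psi=\psi_z$, Equation~\eqref{eq:rel} gives
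\begin{equation}\label{eq:big}
\chi\,(m+1)\,\psi=\kappa_1+E\,,\qquad\text{where}\quad E=\sum_\Gamma(\chi-\chi^\perp_\Gamma)\,\ell_\Gamma D_\Gamma
\end{equation}
is effective with support $V$.

\subsection{Hodge integrals}\label{sec:hodge}

Let $\Lambda=\lambda_h\lambda_{h-1}$ on $\Mb_{h,n}$, with $h\geq2$. Since the Hodge bundle is nef, the integral of $\Lambda$ on an effective cycle of dimension $2h-1$ is non-negative \cite[Section 8.3]{Laz}. The class $\Lambda$ vanishes on the complement of the locus $\M^{rt}_{h,n}$ of curves with rational tails \cite{Fab}. Faber's formula (see \cite{BS} for a proof) states that for $k_i\geq1$ with $\sum k_i=h-2+n$,
\begin{equation}\label{eq:faber}
\int_{\Mb_{h,n}}\Lambda\prod_i\psi_i^{k_i}=c_h\,\frac{(2h-3+n)!}{\prod_i(2k_i-1)!!}\,,\qquad c_h=\frac{|B_{2h}|}{2^{2h-1}(2h)!}\,.
\end{equation}

By \cite{FP}, the hyperelliptic locus of $\M_h$ has class $\frac{(2^{2h}-1)2^{h-2}}{(2h+1)(h+1)!}\kappa_{h-2}$. The hyperelliptic component of $P_h$ has degree $2h+2$ over this locus, and \eqref{eq:faber} gives $\int\Lambda\kappa_{h-2}=2^{h-1}(h-1)!\,c_h$. Therefore
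\begin{equation}\label{eq:hyp}
\int_{\overline P{}_h^{\,\mathrm{hyp}}}\Lambda\leq16^h\,c_h\,.
\end{equation}

Let $a_1,\dots,a_n$ be integers with sum $2h-2+n$. The divisor $\sum(a_i-1)x_i-K$ defines a section of the universal Jacobian over $\M_{h,n}^{rt}$. By Hain's formula \cite{Hain}, the pull-back of the zero section has class $\Theta^h/h!$, where
\begin{equation}\label{eq:hain}
2\Theta=-\kappa_1+\sum_ia_i^2\psi_i-\sum_{|S|\geq2}\Big(1+\sum_{i\in S}(a_i-1)\Big)^2\delta_S
\end{equation}
and $\delta_S$ is the divisor on which the points of $S$ lie on a rational tail.

\subsection{Teichm\"uller curves}

The closure of a Teichm\"uller curve $T$ in $\overline P_h$ does not meet the vertical boundary \cite[Section 3]{CM}, and $\eta\cdot T>0$. We set
\[\sigma(T)=\frac{\Dh\cdot T}{\eta\cdot T}\,.\]

\begin{lem}\label{lem:teich}
There is a constant $C_0$ with the following property. Let $P$ be a component of $P_h$, with $h\geq3$, and let $Z\subsetneq P$ be a Zariski closed subset. Then $P$ contains a Teichm\"uller curve $T\not\subset Z$ such that $\sigma(T)\le12h$ if $P$ is hyperelliptic, and $\sigma(T)\leq C_0$ otherwise.
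\end{lem}

\begin{proof}
Let $L(T)=(\lambda_1\cdot T)/(\eta\cdot T)$ be the sum of the Lyapunov exponents of $T$ (see \cite{CM}). Noether's formula gives $\sigma(T)=12L(T)-\frac{4h(h-1)}{2h-1}$. Since $L(T)\leq h$ and square-tiled surfaces are dense, the hyperelliptic case follows.

Suppose that $P$ is not hyperelliptic. Its proper orbit closures are countable in number. Choose $T_j$ contained neither in $Z$ nor in any of the first $j$ of them. The curves $T_j$ equidistribute in $P$ by \cite{EMM}, so their Lyapunov exponents converge to those of $P$ by \cite{BEW}. The formula of \cite{EKZ} then shows that $\sigma(T_j)$ tends to $4\pi^2c_{\mathrm{area}}(P)$.

It remains to bound this Siegel--Veech constant. The average of $c_{\mathrm{area}}$ over the components of $P_h$, weighted by their volumes, tends to $1/2$ \cite{Sau,CMSZ}. The volumes of the two parities are asymptotically equal \cite{CMSZ}, and the hyperelliptic volume is negligible \cite{AEZ}. So $P$ carries at least one third of the volume for $h$ large, and $c_{\mathrm{area}}(P)$ is bounded independently of $h$.
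\end{proof}

\section{The class $\psi$ on the minimal strata}\label{sec:psi}

The aim of this section is the following statement.

\begin{prop}\label{prop:semi}
For every $g\geq2$, the line bundle $\psi$ is semiample on $\overline P_g$.
\end{prop}

The corresponding statement on $\Mb_{g,1}$ fails for $g\geq3$ in characteristic zero \cite{Keel}. We follow the classical method of Zariski, Fujita and Keel, which extends sections from a thickening of the locus where the bundle is not ample. The flat structure will provide the sections on this thickening.

Let $\mathcal S$ be the finite set of signatures $\beta=(2g-2;-b_1,\dots,-b_p)$ of any genus, with $p\geq0$, all $b_j\geq2$ and $\chi(\beta)>0$. We denote the associated stratum by $B_\beta$, with no condition on the residues. If $D_\Gamma$ is a vertical divisor of $\overline B_\beta$, then the lower level of $\Gamma$ has a signature $\beta(\Gamma)\in\mathcal S$, and $\chi(\beta(\Gamma))<\chi(\beta)$.

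\begin{lem}\label{lem:ext}
Let $\beta\in\mathcal S$ and $m\geq1$. There is $m'\geq m$ such that the following holds for $k$ large and divisible enough. Every section of $\psi^k$ on the scheme $m'V$ agrees on $mV$ with a section defined on $\overline B_\beta$.
\end{lem}

\begin{proof}
Let $\pi\colon\overline B_\beta\to M$ be the map to the normalization of the closure of $B_\beta$ in the coarse moduli space of stable pointed curves. By \eqref{eq:big}, a multiple of $E$ is the pull-back of an effective Cartier divisor $E'$ of $M$, and $\psi^c(-E')$ is an ample line bundle on $M$ for some $c>0$. As $\psi$ is nef, Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz} gives an integer $j$ such that $j\pi^*E'\geq mV$ and
\[H^1(M,\psi^k(-jE'))=0\]
for all multiples $k\geq jc$ of $c$. So $H^1(\overline B_\beta,\psi^k(-j\pi^*E'))$ injects into $H^0(M,R^1\pi_*\OO\otimes\psi^k(-jE'))$.

A differential with one level is determined up to scale by its pointed curve, so $\pi$ has finite fibres outside $V$. Hence $R^1\pi_*\OO$ is killed by the ideal of $iE'$ for some $i$. It follows that the map
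\[H^1\big(\overline B_\beta,\psi^k(-(i+j)\pi^*E')\big)\longrightarrow H^1\big(\overline B_\beta,\psi^k(-j\pi^*E')\big)\]
is zero. It suffices to choose $m'$ with $m'V\geq(i+j)\pi^*E'$.
\end{proof}

We now describe the operation of forgetting the upper levels. Let $x$ be a point of $D_\Gamma\subset\overline B_\beta$ and consider a node of $x$ given by an edge of $\Gamma$. By the normal form theorem \cite[Theorem 4.3]{BCGGM}, the universal curve near this node has an equation $uv=f$ in which a rescaling of the differential reads
\begin{equation}\label{eq:normal}
(v^{-k}+\rho)\,\frac{dv}{v}\,.
\end{equation}
Here $v$ is a coordinate on the lower branch, and $f$ and $\rho$ are holomorphic functions on the base.

We cut the curves along all these necks and keep the side containing $z$. Then we fill in the discs $\{|v|<\epsilon\}$, endowed with the forms \eqref{eq:normal}. The result is a holomorphic family of stable pointed curves on a neighbourhood of $x$. Over $B_\beta$ it defines a map $r_\Gamma$ to $B_{\beta(\Gamma)}$, up to the labelling of the poles.

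The map $r_\Gamma$ does not depend on the choice of $v$. Indeed, let $v'$ be another coordinate in which the same differential has the form \eqref{eq:normal}. On a small circle $|v|=\epsilon'$, and for fibres near $x$, we have $v'=\zeta vw$ with $\zeta^k=1$ and $w$ close to $1$. Comparing primitives gives
\[w^{-k}-k\rho\,v^k\log w=1+cv^k\]
for a constant $c$ such that $|c|\epsilon'^k$ is small. By the implicit function theorem, $w$ extends to the whole disc and stays close to $1$. So the two fillings are isomorphic.

\begin{lem}\label{lem:retr}
Let $s$ be a section of $\psi^k$ on $\overline B_{\beta(\Gamma)}$ which is invariant under relabelling the poles.
\begin{enumerate}
\item The pull-back $r_\Gamma^*s$ extends to a holomorphic section of $\psi^k$ near $D_\Gamma$.
\item Let $x\in D_\Gamma\cap D_{\Gamma'}$, the passage $\Gamma'$ being lower than $\Gamma$. Let $\Gamma''$ be the graph that it induces on the lower level of $\Gamma$. Then $r_\Gamma$ sends the points of $B_\beta$ near $x$ to points near $D_{\Gamma''}$, and on these points
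\[r_{\Gamma''}\circ r_\Gamma=r_{\Gamma'}\,,\qquad|t_{\Gamma''}|^{\ell_{\Gamma''}}\circ r_\Gamma\asymp|t_{\Gamma'}|^{\ell_{\Gamma'}}\,.\]
\end{enumerate}
\end{lem}

\begin{proof}
The operation does not modify a neighbourhood of $z$. So $r_\Gamma$ extends to a map to the moduli space of stable curves which pulls $\psi$ back to $\psi$. By compactness, $s$ is bounded for a continuous metric on $\psi$. Hence $r_\Gamma^*s$ is locally bounded, which proves (1).

The part of the surface lying below the passage $\Gamma$ is kept together with its differential. It contains the two levels adjacent to $\Gamma'$ and the lower ends of the necks of $\Gamma'$. Therefore the ratio of sizes across $\Gamma'$ is the same before and after applying $r_\Gamma$, and the same coordinates \eqref{eq:normal} can be used for these necks. This proves (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:semi}]
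Let $x\in\overline P_g$. Its lowest level is a point $y$ of some $\overline B_{\beta_0}$, lying outside the vertical boundary. Let $\ell$ be an upper bound for the numbers $\ell_\Gamma$ of all the signatures of $\mathcal S$.

By descending induction on $\chi(\beta)$, we choose integers $m_\beta\geq1$ together with the integers $m'_\beta$ that Lemma~\ref{lem:ext} associates to them. We require that $m_\gamma\geq\ell\,m'_\beta$ whenever $\chi(\gamma)<\chi(\beta)$. For $k$ large and divisible, we will construct sections $s_\beta$ of $\psi^k$ on $\overline B_\beta$, invariant under relabelling, such that $s_{\beta_0}(y)\neq0$ and
\begin{equation}\label{eq:cong}
s_\beta\equiv r_\Gamma^*s_{\beta(\Gamma)}\pmod{t_\Gamma^{m_\beta}}\qquad\text{for every }D_\Gamma\subset\overline B_\beta\,.
\end{equation}

If $\chi(\beta)\leq\chi(\beta_0)$ and $\beta\neq\beta_0$, we take $s_\beta=0$. By \eqref{eq:big} and the ampleness of $\kappa_1$, there is an invariant section $s_{\beta_0}$ vanishing on $m_{\beta_0}V$ but not at $y$. These sections satisfy \eqref{eq:cong}.

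Suppose that $\chi(\beta)>\chi(\beta_0)$ and that the sections have been constructed for smaller values of $\chi$. Consider a point of $V\subset\overline B_\beta$, its highest passage $\Gamma$ and another passage $\Gamma'$. By Lemma~\ref{lem:retr},
\[r_\Gamma^*s_{\beta(\Gamma)}-r_{\Gamma'}^*s_{\beta(\Gamma')}=r_\Gamma^*\big(s_{\beta(\Gamma)}-r_{\Gamma''}^*s_{\beta(\Gamma'')}\big)\,,\]
and this vanishes along $D_{\Gamma'}$ to order at least $m_{\beta(\Gamma)}/\ell\geq m'_\beta$. Hence the sections $r_\Gamma^*s_{\beta(\Gamma)}$ on the schemes $m'_\beta D_\Gamma$ are locally the restrictions of a single section. They glue to a section on $m'_\beta V$, which is algebraic by GAGA. We extend it using Lemma~\ref{lem:ext} and average over the relabellings. This gives $s_\beta$.

Finally, the section $s_{(2g-2)}$ does not vanish at $x$. This is clear if $x$ has one level. Otherwise it follows from \eqref{eq:cong} for the lowest passage of $x$.
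\end{proof}

\section{Plumbing along differentials of the second kind}\label{sec:glue}

In this section we prove Theorem~\ref{thm:add}. We first treat a fixed differential of the second kind, and then we choose it so as to reach a given component.

\subsection{The cone over a minimal stratum}

Let $P$ be a component of $P_g$ and let $\mathcal T$ be the coarse total space of the line bundle $\psi^{-1}$ on $\overline P$. Its points are multi-scale differentials with a tangent vector $v$ at $z$. Let $\mathcal H\subset\mathcal T$ be the open set where the curve is smooth and $v\neq0$.

By Proposition~\ref{prop:semi}, the ring $R=\bigoplus_{k\geq0}H^0(\overline P,\psi^k)$ is finitely generated and the map $\mathcal T\to\Spec R$ is proper with connected fibres. The fibre over the vertex is the zero section.

\begin{lem}\label{lem:cone}
The map $\mathcal H\to\Spec R$ is an open immersion, and $H^{d}(\mathcal H,\OO)\neq0$ for $d=\cd(P)$.
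\end{lem}

\begin{proof}
A complete curve of $\mathcal T$ meeting $\mathcal H$ would give a curve of $\overline P$ meeting $P$ on which $\psi$ has non-positive degree. This is excluded by \eqref{eq:big}. So Zariski's main theorem gives the first assertion.

The map $\mathcal H\to P$ is affine, and $\OO_P$ is a direct summand of the push-forward of $\OO_{\mathcal H}$. Hence $\cd(\mathcal H)=\cd(P)$. Since $\mathcal H$ is quasi-affine, we conclude by Section~\ref{sec:cd}.
\end{proof}

\subsection{The plumbing map}

For $i=1,\dots,r$, let $P^i$ be a component of $P_{g_i}$, with associated objects $\mathcal T_i$, $\mathcal H_i$ and $R_i$. Put $k_i=2g_i-1$. Let $(Y,\omega_Y)$ be a differential of the second kind of positive genus, with zeroes of orders $\mu$ and poles $w_i$ of orders $2g_i$. As the residues vanish, there are coordinates $y_i$ on disjoint discs $\{|y_i|<\epsilon\}$ centred at the poles such that
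\[\omega_Y=d\big(y_i^{-k_i}\big)\,.\]

For a point $(X,z,\omega)$ of $\overline{P^i}$, there is a unique germ $e\colon(T_zX,0)\to(X,z)$ which is tangent to the identity and pulls the differential of the lowest level back to a monomial form. Its inverse is a $k_i$-th root of the primitive of this differential, suitably normalized. So $e$ depends holomorphically on the point. By compactness, it embeds the unit discs of some hermitian metric on $\psi^{-1}$.

Given small vectors $v_i\in T_{z_i}X_i$, we plumb $X_i$ to $Y$ by identifying the point $y_i$ with the point $e(v_i/y_i)$ for $|v_i|<|y_i|<\epsilon$. When $v_i=0$ this creates a node. We obtain a holomorphic map
\[\Phi\colon U\longrightarrow\overline M_{g,n}\,,\qquad g=g(Y)+g_1+\dots+g_r\,,\]
from a product $U$ of disc bundles in $\mathcal T=\prod\mathcal T_i$ to the coarse moduli space. The plumbed curve is smooth exactly over $\mathcal H=\prod\mathcal H_i$.

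Over $\mathcal H$, we scale $\omega_i$ so that its pull-back by $x\mapsto e(xv_i)$ is $d(x^{k_i})$. Then $\omega_Y$ and the $\omega_i$ glue to a holomorphic differential of type $\mu$. Since $U\cap\mathcal H$ is connected, its image lies in one component $Q$ of $\PO_g(\mu)$.

\begin{prop}\label{prop:plumb}
This component satisfies $\cd(Q)\geq\cd(P^1)+\dots+\cd(P^r)$.
\end{prop}

\begin{proof}
Let $R=\bigotimes R_i$ and let $\widehat R$ be its completion at the irrelevant ideal. Let $\widehat{\mathcal T}$ and $\widehat{\mathcal H}$ be the base changes of $\mathcal T$ and $\mathcal H$ to $\Spec\widehat R$. The scheme $\widehat{\mathcal T}$ is proper over $\widehat R$, and its formal completion is that of $\mathcal T$ along the zero section.

The restrictions of $\Phi$ to the infinitesimal neighbourhoods of the zero section are algebraic by GAGA. By \cite[Th\'eor\`eme 5.4.1]{EGA} they come from a morphism
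\[\widehat\Phi\colon\widehat{\mathcal T}\longrightarrow\overline M_{g,n}\,.\]
Inclusions between coherent ideals of $\widehat{\mathcal T}$ can be checked on the formal completion. So $\widehat\Phi$ inherits two properties of $\Phi$: it factors through the closure of $Q$, and the preimage of $M_{g,n}$ is $\widehat{\mathcal H}$.

It follows that $\widehat{\mathcal H}\to\Spec\widehat R\times Q$ is proper. It is quasi-finite by Lemma~\ref{lem:cone}, hence finite. Thus $\widehat{\mathcal H}\to Q$ is an affine morphism. For $d=\sum\cd(P^i)$, flat base change gives
\[H^d\big(Q,\widehat\Phi_*\OO_{\widehat{\mathcal H}}\big)=H^d(\widehat{\mathcal H},\OO)=H^d(\mathcal H,\OO)\otimes_R\widehat R\,.\]

The graded $R$-module $H^d(\mathcal H,\OO)$ is non-zero by Lemma~\ref{lem:cone} and the K\"unneth formula. The annihilator of a non-zero homogeneous element is contained in the irrelevant ideal, so the localization at this ideal is non-zero. As $\widehat R$ is faithfully flat over the local ring, the group above does not vanish.
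\end{proof}

\subsection{The choice of the differential of the second kind}

\begin{proof}[Proof of Theorem~\ref{thm:add}]
We choose the components $P^i$ such that $\cd(P^i)=\cd(P_{g_i})$. We may assume that the sum of these numbers is positive.

We first construct a differential of the second kind of genus one. Take a flat torus with a marked point, and cut it along a horizontal closed geodesic of length $1$ through this point. Slit each surface $(\mathbb P^1,d(x^{k_i}))$ along the segment $[0,1]$. Now glue these $r+1$ pieces cyclically, the upper side of each cut to the lower side of the next one. The result $Y_1$ has genus $1$, a single zero, and poles of orders $2g_i$ without residues.

Next we apply the surgeries of \cite[Section 4.2]{KZ}. We bubble $g-\sum g_i-1\geq1$ handles at the zero of $Y_1$, and then we break up this zero according to $\mu$. Both surgeries take place in a small neighbourhood of the zero. So the result $Y$ is still of the second kind, and the surgeries commute with the plumbing.

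By \cite[Section 4.2]{KZ}, the angle at which the last handle is bubbled can be chosen to give either parity of the spin structure to the plumbed surface. Moreover, breaking a zero into zeroes of even orders preserves the parity. Hence Proposition~\ref{prop:plumb} proves the inequality for one component of $\PO_g(\mu)$, and for one component of each parity if all the $m_i$ are even.

These components are not affine. So they are not hyperelliptic, the hyperelliptic components being finite quotients of spaces $M_{0,N}$. By the classification of \cite{KZ}, which applies as $g\geq4$, we have obtained all the non-hyperelliptic components.
\end{proof}

\section{Regular functions on the minimal strata}\label{sec:test}

In this section we prove Proposition~\ref{prop:base} and Theorem~\ref{thm:main}. Section~\ref{sec:deg} describes some degenerations inside the horizontal divisor, Section~\ref{sec:enum} counts them, and Section~\ref{sec:curves} contains the test curves. Throughout, $g=h+1$ with $h\geq4$.

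\subsection{Degenerations in the horizontal divisor}\label{sec:deg}

Let $W=\PO_h(2h;-1,-1)$, with zero $z$ and poles $p$ and $q$. Identifying $p$ with $q$ gives a map $\iota\colon\overline W\to\overline P_g$ whose image is $\Dh$. If necessary we blow up the boundary of $\overline W$ to make $\iota$ a morphism. This affects none of the numbers below.

The stratum $W$ has three components \cite{Boi}, and so does $P_g$ \cite{KZ}. Each component of $\overline P_g$ meets $\Dh$, for instance at the cusps of its Teichm\"uller curves. Hence each of them contains exactly one irreducible component of $\Dh$.

Let $E_1$ and $E_h$ be the vertical divisors of $\overline P_g$ whose graph has one edge and an upper vertex of genus $1$ and $h$ respectively. Their upper levels vary in $P_1=\M_{1,1}$ and $P_h$, and their numbers $\ell_\Gamma$ are $1$ and $2h-1$.

\begin{lem}\label{lem:deg}
Over $\M^{rt}_{h,3}$ the following holds.
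\begin{enumerate}
\item The space $\overline W$ meets neither $\delta_{zp}$ nor $\delta_{zq}$.
\item We have $\iota^*E_1=\delta_{pq}$ and $\iota^*E_h=\delta_{zpq}$, and the image of $\iota$ meets no other vertical divisor.
\item The divisor $\delta_{zpq}$ of $\overline W$ has degree $2h-1$ over each component of $P_h$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $z$ and $p$ are alone on a tail. The node joining $p$ and $q$ is horizontal, so the component of $q$ is on the lowest level. This contradicts the irreducibility of this level, and (1) follows.

Suppose that $p$ and $q$ lie on a tail which is joined to the component of genus $h$ by a rational bridge containing $z$. We exclude this case by the residue argument used in \cite[Section 5.1]{CG}. The bridge carries the form $x^{2h}dx/(x-1)^2$, whose residues are $\pm2h$. This violates the global residue condition.

In the two remaining cases the glued curve has two components and one vertical node. It lies in $E_1$ if the tail contains only $p$ and $q$, and in $E_h$ if it also contains $z$. The smoothing parameter of this node is a local equation for both sides of the equalities in (2).

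In the last case the tail carries the form
\[\frac{x^{2h}\,dx}{(x-1)(x-\zeta)}\,,\qquad\zeta\neq0,1\,.\]
Its residue at infinity vanishes if and only if $\zeta^{2h}=1$, which gives $2h-1$ tails. Each of them has one class of prong-matchings, and the smoothing parameter is a coordinate on the space of multi-scale differentials. This proves (3).
\end{proof}

\subsection{Some intersection numbers}\label{sec:enum}

The space $\overline W$ has dimension $2h$, so $\Lambda$ defines a curve class on it. We put $c'_h=2^{2h-1}(2h-1)!\,c_h$. For a divisor class $D$ we define
\[\langle D\rangle=\frac1{c'_h}\int_{\overline W}\Lambda\cdot D\,.\]
This number is non-negative if $D$ is effective, and it depends only on the restriction of $D$ over $\M_{h,3}^{rt}$.

Let $\mathcal C^3$ be the third fibre power of the universal curve over $\M_h$. Its diagonals and its relative canonical classes pull back to $\M^{rt}_{h,3}$ as
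\begin{equation}\label{eq:diag}
\Delta_{ij}=\delta_{ij}+\delta_{zpq}\,,\qquad K_p=\psi_p-\delta_{zp}-\delta_{pq}-\delta_{zpq}\,,
\end{equation}
and similarly for $K_q$.

\begin{prop}\label{prop:numbers}
Let $F(x)=\prod_{j=1}^{2h-1}(1+x/j)$. Then
\[\langle\Delta_{zp}\rangle=\int_{-1}^0F(x)\,dx\,,\qquad\langle\Delta_{pq}\rangle=\int_{-1}^1F(x)\,dx\,,\qquad\langle K_p+\Delta_{pq}\rangle=2h\,.\]
\end{prop}

The proof is valid for all $h\geq2$. For $h=3$ we have $\int_{\Mb_3}\lambda_1\Lambda=1/1451520$, and the first two formulas amount to the divisor classes $1900\,\lambda_1$ and $19008\,\lambda_1$ on $\M_3$. These are the numbers obtained with the Porteous formula in \cite[Section 4]{CG}.

\begin{proof}
We first reduce to integrals of Hain's class, then we write these as residues, and finally we evaluate the residues.

\smallskip
Consider the subscheme of $\mathcal C^3$ where $2hz-p-q-K$ is trivial. All its components have dimension at least $2h$. Outside the diagonals it is the smooth stratum $W$ (see \cite{Sch}). Its intersection with the diagonals consists of $\PO_h(2h;-2)$ and $P_h$, which have dimension $2h-1$. So the closure of $W$ in $\mathcal C^3$ has class $\Theta^h/h!$, for the weights $(a_z,a_p,a_q)=(2h+1,0,0)$. Define
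\begin{align*}
I(a)&=\int_{\Mb_{h,2}}\Lambda\,e^{\Theta}&&\text{for the weights }(2h-a,a),\\
J&=\int_{\Mb_{h,3}}\Lambda\,\psi_p\,e^\Theta&&\text{for the weights }(2h+1,0,0).
\end{align*}
The class $\Theta$ comes from $\mathcal C^3$, and the map to $\mathcal C^3$ contracts $\delta_{zpq}$. Restricting to the diagonals and using \eqref{eq:diag}, we get
\begin{equation}\label{eq:IJ}
c'_h\langle\Delta_{zp}\rangle=I(0)\,,\qquad c'_h\langle\Delta_{pq}\rangle=I(-1)\,,\qquad c'_h\langle K_p+\Delta_{pq}\rangle=J-I(0)\,.
\end{equation}

For power series $f_i$, write $[f_1,\dots,f_n]=\int_{\Mb_{h,n}}\Lambda\,e^{-\kappa_1/2}\prod f_i(\psi_i)$, and let $e_a=e^{a^2\psi/2}$. We expand the boundary terms of \eqref{eq:hain} with the self-intersection formula. The class $\psi_p$ vanishes on $\delta_{zp}$ and $\delta_{pq}$, and it is the class of a point on the factor $\Mb_{0,4}$ of $\delta_{zpq}$. Therefore
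\begin{equation}\label{eq:expand}
\begin{split}
I(a)&=[e_{2h-a},e_a]-\Big[\frac{e_{2h-1}-1}{\psi}\Big]\,,\\
J&=[e_{2h+1},1,\psi]-\Big[\frac{e_{2h}-1}{\psi},\psi\Big]-\Big[\frac{e_{2h-1}-1}{\psi}\Big]\,.
\end{split}
\end{equation}

\smallskip
By \cite{KMZ}, the factor $e^{-\kappa_1/2}$ may be replaced by a sum over $m\geq0$, with weight $1/m!$, of $m$ extra points carrying $\psi(1-e^{\psi/2})$. The exponents at these points are at least $2$.

We denote by $\{k_1,\dots,k_n\}$ the left hand side of \eqref{eq:faber}. We denote by $\{k_1,\dots,k_n\}^*$ its right hand side, extended to $k_i\geq-1$ by $(-1)!!=1$ and $(-3)!!=-1$. Both are zero unless $\sum k_i=h-2+n$. The starred numbers satisfy the string equation, provided that exponents $0$ are lowered to $-1$ rather than discarded. Indeed, $\sum k_i=h-1+n$ gives $\sum(2k_i-1)=2h-2+n$.

By induction on $n$, the two numbers agree when all the $k_i$ are non-negative and at most one is zero. If $\mathbf k$ is a list of exponents at least $2$, the string equation then gives
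\[\{0,0,\mathbf k\}=\{0,0,\mathbf k\}^*-\{-1,\mathbf k\}^*,\qquad
\{0,0,1,\mathbf k\}=\{0,0,1,\mathbf k\}^*-\{-1,1,\mathbf k\}^*-\{-1,\mathbf k\}^*.\]
These corrections cancel the terms $-1$ in the numerators of \eqref{eq:expand}. Denoting by $[\dots]^*$ the brackets computed with the starred numbers, we obtain
\[I(a)=[e_{2h-a},e_a]^*-[e_{2h-1}/\psi]^*,\qquad J=[e_{2h+1},1,\psi]^*-[e_{2h}/\psi,\psi]^*-[e_{2h-1}/\psi]^*.\]

Let $f\mapsto\hat f$ be the linear map sending $\psi^k$ to $u^{2k}/(2k-1)!!$, and let $S=\sinh u$. This map acts as follows:
\[e_a\longmapsto\cosh au\,,\qquad e_a/\psi\longmapsto\frac{d}{du}\Big(\frac{\cosh au}{u}\Big)\,,\qquad\psi(1-e^{\psi/2})\longmapsto u^2-uS\,.\]
The condition on $\sum k_i$ is imposed by taking the residue at $u=0$ of $u^{3-2h}\prod(\hat f_i/u^2)\,du$. Summing the binomial series in $m$ gives
\[[f_1,\dots,f_n]^*=c_h\,(2h-3+n)!\,\Res\frac{u^{1-n}\,\hat f_1\cdots\hat f_n}{S^{2h-2+n}}\,du\,.\]

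\smallskip
We integrate by parts in the terms containing a derivative. This gives
\begin{align*}
I(a)&=c_h(2h-1)!\,\Res\frac{\cosh((2h-a)u)\cosh(au)-\cosh((2h-1)u)\cosh u}{uS^{2h}}\,du\,,\\
J-I(0)&=c_h(2h)!\,\Res\frac{\cosh((2h+1)u)-\cosh(2hu)\cosh u}{S^{2h+1}}\,du\,.
\end{align*}
The first numerator equals $\frac12\big(\cosh((2h-2a)u)-\cosh((2h-2)u)\big)$, and the second one equals $S\sinh(2hu)$. Since even functions have no residue, we may replace these hyperbolic cosines and $\sinh(2hu)$ by exponentials. We get
\[I(a)=c'_h\int_{-1}^{-a}G(x)\,dx\,,\qquad J-I(0)=2h\,c'_h\,G(0)\,,\qquad\text{where}\quad G(x)=\Res\frac{2e^{2xu}\,du}{(1-e^{-2u})^{2h}}\,.\]
The substitution $s=1-e^{-2u}$ shows that $G(x)$ is the coefficient of $s^{2h-1}$ in $(1-s)^{-x-1}$. So $G=F$, and we conclude by \eqref{eq:IJ}.
\end{proof}

\begin{cor}\label{cor:asym}
When $h$ tends to infinity, $\langle\delta_{pq}\rangle=o(h)$ and $\langle\delta_{zpq}\rangle=o(1)$. The part of $\delta_{zpq}$ lying over the hyperelliptic component of $P_h$ contributes at most $2\cdot4^h/(2h-2)!$.
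\end{cor}

\begin{proof}
For $-1\leq x<0$, the number $F(x)$ lies in $[0,1]$ and tends to $0$, because the harmonic series diverges. For $-1\leq x<1$, the same is true of
\[\frac{F(x)}{2h}=\prod_{j=1}^{2h-1}\Big(1-\frac{1-x}{j+1}\Big)\,.\]
The first two estimates follow from Proposition~\ref{prop:numbers}, Equation~\eqref{eq:diag} and dominated convergence. The last one follows from Lemma~\ref{lem:deg}~(3) and Equation~\eqref{eq:hyp}.
\end{proof}

\subsection{The test curves}\label{sec:curves}

Assume that $P_g$ is affine. Then every boundary divisor is a polar divisor of some regular function. Each component of $\overline P_g$ contains one horizontal divisor. So, taking suitable powers on the three components, we find a regular function $f$ on $P_g$ such that
\begin{equation}\label{eq:div}
\operatorname{div}(f)=Z-a\,\Dh-\sum_Db_D\,\ell_D\,D\qquad\text{with }a>0\,.
\end{equation}
Here $Z$ is effective and has no component in the boundary. The sum runs over the irreducible vertical divisors, $\ell_D$ is the number $\ell_\Gamma$ of the graph of $D$, and the $b_D$ are rational numbers.

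\smallskip
\noindent\textbf{First curve.}
Let $D$ be a component of $E_1$ or $E_h$. We fix a general differential on the lower level and let the upper level run through a Teichm\"uller curve $T$. For $E_1$ this is the curve $\Mb_{1,1}$.

\begin{prop}\label{prop:first}
If $D\subset E_1$, then $b_D\leq12a$. If $D\subset E_h$, then $b_D\leq12ha$ when the upper level lies in the hyperelliptic component, and $b_D\leq C_0a$ otherwise.
\end{prop}

\begin{proof}
After a finite base change, $T$ maps to $D$ and meets no other vertical divisor. The degrees of $\eta$ and $\Dh$ on it are those of the upper level. The component containing $z$ is constant, so $\psi\cdot T=0$. By \eqref{eq:rel} we obtain $\ell_DD\cdot T=-\eta\cdot T$. If $T$ is not contained in $Z$, then \eqref{eq:div} gives
\[0\leq Z\cdot T=(a\,\sigma(T)-b_D)\,\eta\cdot T\,.\]
For $E_1$ these curves cover $D$ and $\sigma(T)=12$. For $E_h$ we choose $T$ by Lemma~\ref{lem:teich}.
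\end{proof}

\smallskip
\noindent\textbf{Second curve.}
The second test curve is the class $\Lambda\cap[\overline W]$, pushed forward to the horizontal divisor.

\begin{prop}\label{prop:second}
We have $\langle\iota^*\Dh\rangle\leq-4h$.
\end{prop}

\begin{proof}
The pull-back to $\overline P_g$ of the boundary divisor $\delta_{\mathrm{irr}}$ of $\Mb_{g,1}$ is the sum of $\Dh$ and an effective vertical divisor. The latter remains effective on $\overline W$, so $\langle\iota^*\Dh\rangle\leq\langle\iota^*\delta_{\mathrm{irr}}\rangle$. Over $\M_{h,3}^{rt}$, the self-intersection formula for the gluing map and Equation~\eqref{eq:diag} give
\[\iota^*\delta_{\mathrm{irr}}=-\psi_p-\psi_q+\delta_{zp}+\delta_{zq}=-(K_p+\Delta_{pq})-(K_q+\Delta_{pq})\,.\]
The result follows from Proposition~\ref{prop:numbers} and the symmetry between $p$ and $q$.
\end{proof}

\smallskip
\noindent\textbf{Conclusion.}
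We now compare the information given by the two curves.

\begin{proof}[Proof of Proposition~\ref{prop:base}]
The divisor $Z$ contains no component of $\Dh$, so $\iota^*Z$ is effective. By \eqref{eq:div},
\[0\leq\langle\iota^*Z\rangle=a\langle\iota^*\Dh\rangle+\sum_Db_D\,\ell_D\langle\iota^*D\rangle\,.\]
Each number $\langle\iota^*D\rangle$ is non-negative. By Lemma~\ref{lem:deg} it vanishes unless $D$ is contained in $E_1$ or $E_h$. Using Propositions~\ref{prop:first} and~\ref{prop:second} and the last estimate of Corollary~\ref{cor:asym}, and dividing by $a$, we obtain
\[4h\leq12\,\langle\delta_{pq}\rangle+(2h-1)\Big(C_0\,\langle\delta_{zpq}\rangle+\frac{24h\cdot4^h}{(2h-2)!}\Big)\,.\]
By Corollary~\ref{cor:asym} the right hand side is $o(h)$. Hence $P_g$ is not affine for $g$ large, and $\cd(P_g)\geq1$ by Serre's criterion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let
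\[\alpha=\sup_{g\geq2}\frac{\cd(P_g)}{g}\,.\]
This number is finite since $\dim P_g=2g-1$, and it is positive by Proposition~\ref{prop:base}. Given $\varepsilon>0$, choose $g_1$ such that $\cd(P_{g_1})\geq(\alpha-\varepsilon/2)g_1$. We apply Theorem~\ref{thm:add} with all the $g_i$ equal to $g_1$. Every non-hyperelliptic component $Q$ of genus $g$ satisfies
\[\cd(Q)\geq\Big\lfloor\frac{g-2}{g_1}\Big\rfloor\cd(P_{g_1})\,,\]
and this is at least $(\alpha-\varepsilon)g$ for $g$ large. This is the second assertion. Applied to the minimal stratum, and combined with $\cd(P_g)\leq\alpha g$, it gives the first one.
\end{proof}

A variety which has an open cover by $N$ affine sets, or an affine stratification with $N$ layers, has cohomological dimension less than $N$ (see \cite{RV}). Theorem~\ref{thm:main} therefore has the following consequence.

\begin{cor}\label{cor:cover}
Let $\varepsilon>0$, and let $Q$ be a non-hyperelliptic component of a holomorphic stratum whose genus $g$ is large enough in terms of $\varepsilon$. Every affine open cover of $Q$ has more than $(\alpha-\varepsilon)g$ members, and every affine stratification of $Q$ has more than $(\alpha-\varepsilon)g$ layers.
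\end{cor}

\begin{thebibliography}{BCGGM}

\bibitem[AEZ]{AEZ} J.~Athreya, A.~Eskin and A.~Zorich, \emph{Right-angled billiards and volumes of moduli spaces of quadratic differentials on $\mathbb CP^1$}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[BCGGM]{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky and M.~M\"oller, \emph{The moduli space of multi-scale differentials}, arXiv:1910.13492.

\bibitem[Boi]{Boi} C.~Boissy, \emph{Connected components of the strata of the moduli space of meromorphic differentials}, Comment. Math. Helv. 90 (2015).

\bibitem[BEW]{BEW} C.~Bonatti, A.~Eskin and A.~Wilkinson, \emph{Projective cocycles over $SL(2,\mathbb R)$ actions: measures invariant under the upper triangular group}, Ast\'erisque 415 (2020).

\bibitem[BS]{BS} A.~Buryak and S.~Shadrin, \emph{A new proof of Faber's intersection number conjecture}, Adv. Math. 228 (2011).

\bibitem[CG]{CG} A.~Castorena and Q.~Gendron, \emph{On the locus of genus $3$ curves that admit meromorphic differentials with a zero of order $6$ and a pole of order $2$}, Ann. Inst. Fourier 72 (2022).

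\bibitem[Che]{Chen} D.~Chen, \emph{Nonvarying, affine and extremal geometry of strata of differentials}, Math. Proc. Cambridge Philos. Soc. 176 (2024).

\bibitem[CCM]{CCM} D.~Chen, M.~Costantini and M.~M\"oller, \emph{On the Kodaira dimension of moduli spaces of Abelian differentials}, Camb. J. Math. 12 (2024).

\bibitem[CM]{CM} D.~Chen and M.~M\"oller, \emph{Nonvarying sums of Lyapunov exponents of Abelian differentials in low genus}, Geom. Topol. 16 (2012).

\bibitem[CMSZ]{CMSZ} D.~Chen, M.~M\"oller, A.~Sauvaget and D.~Zagier, \emph{Masur--Veech volumes and intersection theory on moduli spaces of Abelian differentials}, Invent. Math. 222 (2020).

\bibitem[CY]{CY} D.~Chen and F.~Yu, \emph{An algebro-geometric perspective on the topology of moduli spaces of differentials}, arXiv:2601.13127.

\bibitem[CMZ]{CMZ} M.~Costantini, M.~M\"oller and J.~Zachhuber, \emph{The Chern classes and Euler characteristic of the moduli spaces of Abelian differentials}, Forum Math. Pi 10 (2022).

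\bibitem[EKZ]{EKZ} A.~Eskin, M.~Kontsevich and A.~Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES 120 (2014).

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\mathbb R)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[Fab]{Fab} C.~Faber, \emph{A conjectural description of the tautological ring of the moduli space of curves}, in Moduli of curves and abelian varieties, Vieweg, 1999.

\bibitem[FP]{FP} C.~Faber and R.~Pandharipande, \emph{Logarithmic series and Hodge integrals in the tautological ring}, Michigan Math. J. 48 (2000).

\bibitem[Gen]{Gen} Q.~Gendron, \emph{Les strates ne poss\`edent pas de vari\'et\'es compl\`etes}, C. R. Math. Acad. Sci. Paris 358 (2020).

\bibitem[Gro]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES 11 (1961).

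\bibitem[Hai]{Hain} R.~Hain, \emph{Normal functions and the geometry of moduli spaces of curves}, in Handbook of moduli, vol.~I, International Press, 2013.

\bibitem[Har]{Har} R.~Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. 88 (1968).

\bibitem[KMZ]{KMZ} R.~Kaufmann, Yu.~Manin and D.~Zagier, \emph{Higher Weil--Petersson volumes of moduli spaces of stable $n$-pointed curves}, Comm. Math. Phys. 181 (1996).

\bibitem[Kee]{Keel} S.~Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).

\bibitem[KZ]{KZ} M.~Kontsevich and A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Mon]{Mon} G.~Mondello, \emph{On the cohomological dimension of the moduli space of Riemann surfaces}, Duke Math. J. 166 (2017).

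\bibitem[Mul]{Mul} S.~Mullane, \emph{Semipositivity and complete subvarieties of projectivised strata of holomorphic differentials}, arXiv:2610.41287.

\bibitem[RV]{RV} M.~Roth and R.~Vakil, \emph{The affine stratification number and the moduli space of curves}, CRM Proc. Lecture Notes 38 (2004).

\bibitem[Sau]{Sau} A.~Sauvaget, \emph{Volumes and Siegel--Veech constants of $\mathcal H(2g-2)$ and Hodge integrals}, Geom. Funct. Anal. 28 (2018).

\bibitem[Sch]{Sch} J.~Schmitt, \emph{Dimension theory of the moduli space of twisted $k$-differentials}, Doc. Math. 23 (2018).

\end{thebibliography}

\end{document}
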